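# Dynamic Planar Convex Hulls in Near-Logarithmic Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1981 Overmars and van Leeuwen showed how to maintain the convex hull of $n$ points in the plane in $O(\log^2 n)$ time per insertion or deletion. The faster general structures found since are amortized and give up part of this functionality. We give a deterministic linear-space structure with worst-case update time $O(\log n\,\log\log n\,(\log\log\log n)^2)$. It answers both decomposable and non-decomposable hull queries in $O(\log n)$ time, steps along the hull in constant time, and maintains the hull's size, area and perimeter. The update time is optimal up to a factor $(\log\log n)^{1+o(1)}$.

## 1. Introduction

Wang [18] maintains a convex hull under window-sliding updates in constant amortized time, and Brewer, Brodal and Wang [1] obtain constant worst-case time for updates at the ends of a simple path. These structures support fast hull reporting and *non-decomposable* queries, such as intersecting the hull with a line.

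For arbitrary updates, the main results are as follows. A dash means that no logarithmic or polylogarithmic bound is claimed as part of the result.

| Structure | Update | Extreme point, tangents | Line intersection | Size, area |
|---|---|---|---|---|
| Overmars–van Leeuwen [16] | $O(\log^2 n)$ worst case | $O(\log n)$ | $O(\log n)$ | $O(1)$ |
| Chan [3] | $O(\log^{1+\varepsilon}n)$ amortized | $O(\log n)$ | – | – |
| Brodal–Jacob [2] | $O(\log n)$ amortized | $O(\log n)$ | – | – |
| Chan [5], randomized | $f(n)$ amortized | – | $f(n)$ | – |
| **This paper** | $\log n\,(\log\log n)^{1+o(1)}$ **worst case** | $O(\log n)$ | $O(\log n)$ | $O(1)$ |

Here $f(n)=2^{O(\sqrt{\log\log n\log\log\log n})}\log n$.

To our knowledge, $O(\log^2 n)$ has remained the best update time under *each one* of the following requirements:

- worst-case updates with polylogarithmic queries;
- line-intersection queries in $O(\log n)$ time;
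- reporting $j$ consecutive hull vertices in $O(\log n+j)$ time;
- maintaining the size, area or perimeter of the hull.

Brodal and Jacob [2] raise the second and third as open questions, and [10] gives a recent account of the state of the art. We meet all four requirements at once.

**Theorem 1.** *There is a deterministic $O(n)$-space structure for a set of $n$ points in the plane that supports arbitrary insertions and deletions in*
$$O\big(\log n\cdot\log\log n\cdot(\log\log\log n)^2\big)$$
*worst-case time, and answers the following queries in worst-case time.*

1. *In $O(1)$ time: the number of hull vertices, the area, the perimeter, and the neighbours of a given hull vertex.*
2. *In $O(\log n)$ time: the extreme point in a direction, the tangents from a point, whether a point is in the hull, the edges crossed by a line, the area cut off by a line, and the $i$-th hull vertex.*

The model is the real RAM, with square roots needed only for the perimeter. Updates require $\Omega(\log n)$ time for such query bounds [2]. We do not reach $O(\log n)$, and that remains open. Also, our search tree on the hull is generated as it is traversed, whereas that of [16] is stored.

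**Approach.** The structure of [16] recomputes $\log n$ bridges per update, each by a search among up to $n$ points. We replace each bridge by a line with $\Theta(k)$ points above it on either side, where $k$ is polylogarithmic. This line stays useful for $k$ updates. Each point is stored only at the highest node whose line it lies above, so all the stored sets are small.

Section 3 shows that the exact hull can be recovered by searching only these small sets. Section 4 maintains the sets with $O(\log n)$ point moves per update.

Levels that survive many deletions are familiar from shallow cuttings, as in [4]. Polylogarithmic-size secondary structures and bootstrapping come from [3]. Searching a hull through bridges alone appears in [8]. Other tools are credited where they are used.

## 2. Preliminaries

We maintain the upper hull; the lower hull is symmetric. Identify a point $(a,b)$ with the line $\ell(t)=at+b$, and write $h_S(t)=\max_{\ell\in S}\ell(t)$.

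The upper hull vertices, from left to right, are the lines appearing on the envelope $h_S$. We call them *hull lines*. An *edge* is a pair $(p,m)$ of consecutive hull lines, and it lies *at* the abscissa where they meet. A line is *on top at $t$* if $\ell(t)=h_S(t)$. It is *above* the point $(s,y)$ if $\ell(s)>y$.

We assume that slopes are distinct and no three lines are concurrent. To enforce this, keep only the highest point of each $x$-coordinate and symbolically replace $(a,b)$ by $(a,b+\epsilon a^2)$. This preserves the vertices of the upper hull. All our tests have constant degree in the input, so each still takes constant time.

Fix an edge weight $\omega(p,m)\in\mathbb R^{O(1)}$ computable in constant time. For a hull line $p$, let $W(p)$ be the total weight of the edges to its left.

**Definition.** A *hull structure* is a deterministic linear-space dynamic structure with two interfaces.

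- **List.** It returns the first and last hull lines, and the neighbours of a given hull line, in $O(1)$ time.
- **Tree.** It provides a search tree of height $O(\log(n+2))$. The leaves are the hull lines and the binary nodes are the edges, in order. Unary nodes are allowed. Each node has an $O(1)$-word description. From it one can compute, in $O(1)$ time, the descriptions of its children, its edge or line, and the corresponding values of $W$.

The structure of [16], with subtree sums in its concatenable queues, is a hull structure with $O(\log^2 n)$ worst-case update time. We prove a general speed-up.

**Theorem 2.** *There is an absolute constant $c$ with the following property. Suppose a hull structure has worst-case update time $T(n)\ge\log n$, where $T$ is nondecreasing. Then there is a hull structure with worst-case update time $O(\log n\cdot T(\log^c n))$.*

*Proof of Theorem 1.* Starting from [16], one application of Theorem 2 gives $O(\log n(\log\log n)^2)$, and a second gives the stated bound.

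Let $\omega$ consist of $1$, the length of the edge, and the signed area under it, all computed from unperturbed coordinates. The queries in item 2 are the standard descents in a search tree on the hull with prefix sums. The totals in item 1 are recomputed in $O(\log n)$ time after each update. ∎

We need a version of the bridge search of [16].

**Lemma 3.** *Let $G$ and $F$ be nonempty sets of at most $K$ lines, held in hull structures. Suppose every line of $G$ is above $(s,y)$ and no line of $F$ is. Then $h_G=h_F$ at no more than one $t^*>s$, and $h_G<h_F$ beyond $t^*$. In $O(\log K)$ time we can find $t^*$ and a line of each set attaining its envelope there, or report that $t^*$ does not exist.*

*Proof.* For $t>s$, put
$$\gamma(t)=\frac{h_G(t)-y}{t-s},\qquad \varphi(t)=\frac{h_F(t)-y}{t-s}.$$
Then $\gamma$ decreases strictly from $+\infty$, and $\varphi$ is nondecreasing. So they cross at most once. They cross exactly when the largest slope in $F$ exceeds the largest slope in $G$.

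Search for $t^*$ in both trees, going right at any edge with abscissa at most $s$. Let the current edges be at $t_1,t_2>s$. If $\gamma(t_1)\ge\varphi(t_2)$, then $t^*\ge\min(t_1,t_2)$. Otherwise $t^*<\max(t_1,t_2)$. In either case one search advances.

When one search reaches a line, replace its set by that line. This leaves $t^*$ unchanged, and each remaining step of the other search takes constant time. ∎

## 3. From a routing tree to the hull

Write $h=h_S$. We always keep $S$ in a balanced tree ordered by slope, with subtree sizes. In particular, we know the first and last hull lines.

### 3.1 Routing trees

A *routing tree* has three kinds of nodes: *leaves*, *caps* with one child, and *forks* with two children. Each line of $S$ is stored at exactly one cap or leaf. A line is *under* $w$ if it is stored at a proper descendant of $w$.

The set stored at $w$ is its *group* $G_w$. It is held in a hull structure, with envelope $g_w$ and prefix weights $W_w$.

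Every non-leaf node has an *apex* $(s_w,y_w)$. For a cap we allow $y_w=+\infty$. We require:

- **(R1)** Every line of a cap is above its apex. No line under a node is above that node's apex.
- **(R2)** Each fork $w$ has a *splitter* $x_w$. Lines in its left subtree have slope less than $x_w$, and lines in its right subtree have slope at least $x_w$. Its *guard* $\zeta_w(t)=y_w+x_w(t-s_w)$ satisfies $\zeta_w<h$ everywhere.

Call a node *solid* if it is a fork or a cap with a nonempty group. A solid node has $y_w<h(s_w)$, so:

**(F1)** If $w$ is solid, no line under $w$ is on top at $s_w$.

The *far child* of a fork $w$ at $t$ is its left child if $t\ge s_w$, and its right child otherwise. By (R1) and the slope condition:

**(F2)** Every line in the subtree of the far child has value at most $\zeta_w(t)$ at $t$.

Hence the two lines of an edge are never in different subtrees of a fork. Every edge $(p,m)$ is therefore of one of three types:

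- both lines belong to one group;
- $p\in G_a$ and $m$ is under $a$, in which case we call it a *right exit* of the cap $a$;
- $m\in G_a$ and $p$ is under $a$, in which case we call it a *left exit* of $a$.

A right exit lies at some $t>s_a$, because $p(s_a)>m(s_a)$ and $m$ has the larger slope. Beyond $t$, the line $m$ is higher than every line of $G_a$. So $a$ has at most one right exit, and no line of $G_a$ appears on the hull after it.

Left exits are symmetric. We describe all constructions for the right side and maintain their mirror images for the left.

### 3.2 Probes

For each nonempty cap $a$ we define a path $w_1,w_2,\dots$ from the child of $a$ to a leaf, called its *probe*. We also define thresholds $s_a=\tau_0\le\tau_1\le\cdots$.

A non-leaf node $w=w_i$ is *passed* if

- $g_a(s_w)>y_w$, or
- $w$ is a fork whose guard is above the apex of $a$.

Put $\tau_i=\max(\tau_{i-1},s_w)$ if $w$ is passed, and $\tau_i=\tau_{i-1}$ otherwise. At a fork, the probe goes right if $\tau_i\ge s_w$, and left otherwise.

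The probe depends on $G_a$, the apexes and the splitters. **It does not depend on any other group.**

**Lemma 4.** *Suppose $(p,m)$ is a right exit of $a$ at $t$. Then $m$ is stored at a node $w_j$ of the probe. For every $i<j$ we have $\tau_i<t$, and if $w_i$ is solid then $s_{w_i}\notin(\tau_i,t]$.*

*Proof.* We have $\tau_0<t$. Suppose inductively that $m$ is under $w=w_i$ and that $\tau_{i-1}<t$. If $s_w\le s_a$, both assertions for $i$ are immediate. So let $s_w>s_a$. By (R1), $m(s_a)\le y_a$ and $m(s_w)\le y_w$.

*Suppose $w$ is passed.* If $g_a(s_w)>y_w$, then $g_a(s_w)>m(s_w)$. Since $m\ge g_a$ on $[t,\infty)$, this gives $s_w<t$. Otherwise the guard of $w$ is above the apex of $a$. Then $m\le\zeta_w<h$ throughout $[s_a,s_w]$, and again $s_w<t$. In both cases $s_w\le\tau_i<t$.

*Suppose $w$ is not passed.* Then $\tau_i=\tau_{i-1}<t$. If $w$ is solid, let $z$ be its guard when it is a fork, and any line of $G_w$ when it is a cap. Then
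$$z(s_a)\le y_a<p(s_a),\qquad z(s_w)\ge y_w\ge p(s_w).$$
So $p<z\le h$ beyond $s_w$, which gives $t\le s_w$. Equality is excluded by (F1), applied to $m$.

This proves both assertions for $i$. At a fork they imply that $\tau_i\ge s_w$ exactly when $t\ge s_w$. The probe thus avoids the far child at $t$, and by (F2) it continues towards $m$. ∎

For every nonempty group on the probe, compute its crossing with $G_a$ by Lemma 3. Keep these crossings in a balanced tree. The leftmost one, together with its two lines, is the right *candidate* of $a$.

**Corollary 5.** *If $a$ has a right exit, then that exit is its right candidate.*

*Proof.* By Lemma 4, the exit, at $t$ say, is among the crossings. Any other group crossing at or before $t$ would have a line of value at least $g_a(t)=h(t)$ at $t$. Three lines would then be concurrent. ∎

If $a$ has no right exit, its candidate need not be a hull edge. Our algorithms never assume that it is.

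### 3.3 Offsets

To convert the local weights $W_w$ into global ones, we give each nonempty cap $w$ two numbers $B_w^-$ and $B_w^+$. Put
$$B_w(t)=\begin{cases}B_w^-&t<s_w,\\ B_w^+&t\ge s_w.\end{cases}$$
The mirrored construction uses the opposite convention at $t=s_w$. For all other nodes, $B_w=0$.

We will need sums of these functions along probes. As in link-cut trees [17], give every non-leaf node a *preferred child*. Define $A_w=B_w+A_{\mathrm{pref}(w)}$, with $A_w=0$ at leaves.

If the tree has height $O(H)$, then $A_w$ is a step function with $O(H)$ jumps. Store its jumps in a balanced tree with subtree sums, obtained from the tree of $A_{\mathrm{pref}(w)}$ by one path-copying insertion. Building or evaluating $A_w$ then takes $O(\log H)$ time.

A *run* is a stretch $w_i,\dots,w_{i'}$ of a probe that follows preferred children. Along a run,
$$\sum_{l=i}^{i'}B_{w_l}(\tau)=A_{w_i}(\tau)-A_{w_{i'}}(\tau)+B_{w_{i'}}(\tau).\tag{1}$$
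The *value* of the run is this sum at $\tau=\tau_{i'}$.

Each probe is stored with a partition into runs, which need not be maximal. The runs form an array-based stack, with the deepest run at the bottom, and we store their cumulative values.

We now define the offsets bottom-up. Suppose the right candidate of $a$ is $(p,m)$, at $t$, with $m$ stored at $w_j$. Let $w_i$ be the first node of the run containing $w_j$. Put
$$D=(\text{total value of the runs before }w_i)+\sum_{l=i}^{j-1}B_{w_l}(t),$$
$$B_a^+=W_a(p)+\omega(p,m)-W_{w_j}(m)-D.\tag{2}$$
For a left candidate $(p,m)$ with $p$ stored at $u$, put $B_a^-=W_a(m)-\omega(p,m)-W_u(p)-D$, using the mirrored $D$. If a candidate does not exist, the corresponding offset is $0$.

For a hull line $\ell\in G_u$ that is on top at $t$, define
$$\Psi(\ell)=W_u(\ell)+\sum_{w\text{ proper ancestor of }u}B_w(t).$$
By (F1), this does not depend on the choice of $t$.

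**Lemma 6.** *Every hull line $\ell$ satisfies $W(\ell)=\Psi(\ell)-\Psi(\ell_1)$, where $\ell_1$ is the first hull line.*

*Proof.* We show that $\Psi(m)-\Psi(p)=\omega(p,m)$ for every edge $(p,m)$, evaluating both terms at the abscissa $t$ of the edge. If the two lines share a group, they are consecutive on its envelope and the claim follows.

Suppose the edge is a right exit of $a$. By Corollary 5 it is the candidate. By Lemma 4, $B_{w_l}$ is constant on $[\tau_l,t]$ for each $l<j$. Every term $B_{w_l}$ of $D$ is evaluated within this interval, so $D=\sum_{l<j}B_{w_l}(t)$. By (2),
$$\Psi(m)-\Psi(p)=W_{w_j}(m)+D+B_a^+-W_a(p)=\omega(p,m).$$
Left exits are symmetric. ∎

### 3.4 Queries and updates

**Proposition 7.** *Consider a routing tree of height $O(H)$ with groups of size at most $K$. The data above use $O(H)$ words per node. They provide the List interface, and the Tree interface with height $O(H+\log K)$. Each of the following takes $O(H\log(HK))$ time:*

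*(a) computing the data of one node, given up-to-date data at its descendants;*

*(b) restoring all data after one group changes, provided the tree, splitters and apexes are unchanged and (R1) and (R2) still hold.*

*Proof.* **List.** Each line $p$ keeps the $O(H)$ candidates of the form $(p,m)$ in a balanced tree ordered by abscissa, with a pointer to the leftmost. By Corollary 5, the successor of a hull line $p$ is either one of these lines $m$ or its successor within its group. All these lines belong to $S$ and have larger slope than $p$. The true successor is therefore the one that meets $p$ furthest to the left. Predecessors are symmetric.

**Tree.** A search node consists of a routing node $w$ and a range of consecutive hull lines $p,\dots,p'$, all stored in the subtree of $w$. We start with the root and the whole hull.

- If $w$ is an empty cap, move to its child.
- If $w$ is a fork, the whole range lies in one subtree, since no edge joins the two. Move to the child containing $p$.
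- If $p,p'\in G_w$, the whole range lies in $G_w$, since no line of $G_w$ follows a right exit. Continue in the search tree of $G_w$, treating edges outside the range as unary nodes.
- If exactly one of $p,p'$ is in $G_w$, the range contains a right exit (when $p\in G_w$) or a left exit (when $p'\in G_w$). This exit is the corresponding candidate. Split the range there.
- Otherwise $w$ is a nonempty cap containing neither line. Use the List interface to find abscissas $t,t'$ at which $p,p'$ are on top. If $t<s_w<t'$, the line on top at $s_w$ is in the range, and by (F1) it belongs to $G_w$. Split at the left exit. If not, the range contains no line of $G_w$, since such a line would give exits on both sides of $s_w$. Move to the child.

Each routing node contributes at most three levels, each taking $O(1)$ time.

During the descent we carry $\sigma=\sum B_{w'}(t)-\Psi(\ell_1)$, where the sum is over the proper ancestors $w'$ of $w$. By (F1), $\sigma$ is the same for every $t$ at which a line of the range is on top. Lemma 6 gives $W(\ell)=\sigma+W_w(\ell)$ for the lines of $G_w$ in the range. For the other line of an exit, add or subtract $\omega$.

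**Part (a).** A probe needs $O(H)$ evaluations of $g_a$ and $O(H)$ applications of Lemma 3. Make every probe node its own run. Then compute the candidates, the offsets and $A_a$.

**Part (b).** The data of a node are computed from its subtree alone. So if $G_z$ changes, only $z$ and its ancestors need attention. Make the path to $z$ preferred and apply (a) at $z$. Then process the proper ancestors $a$ bottom-up. If $a$ is a nonempty cap, its probes are unchanged, and we treat each as follows.

1. By binary search, find the prefix $w_1,\dots,w_f$ of the probe that lies on the path to $z$.
2. If $w_f=z$, recompute that one crossing and update the candidate.
3. Pop the runs contained in the prefix, using binary search. Shorten the run containing $w_{f+1}$, if there is one, so that it starts there. Push $w_1,\dots,w_f$ as a single run. Obtain the two new values from (1). The deeper runs are unchanged.
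4. Recompute the offset by (2).

Finally, rebuild $A_a$. Each ancestor takes $O(\log H+\log K)$ time. Afterwards, recompute $\Psi(\ell_1)$ in $O(H)$ time. ∎

## 4. Maintaining a routing tree

Assume $|S|\le N$, where $N$ exceeds a sufficiently large constant. Ignoring rounding, put
$$L=\log N,\quad k=L^C,\quad q=k/L^2,\quad Q=k/2,\quad \Lambda=Q(2\ln N+3),\quad K=10\Lambda.$$
Here $C$ is a large absolute constant. *Polylog* means $L^{O(1)}$ with an exponent independent of $C$. We choose $C$ so that every polylog quantity below is at most $k/L^4$. Note that $K=\Theta(kL)$ and $\log K=O(\log L)$.

### 4.1 Layout

The *base tree* is an AVL tree of splitters whose leaves partition the slope axis. For a base node $v$, let $S_v$ be the set of all lines with slope in its interval, *wherever they are stored*. Let $H=\Theta(L)$ bound the number of levels, including during rebalancing.

To obtain the routing tree, replace each internal base node by a chain of three nodes: a first cap, a second cap, and a fork. The apex of the fork equals the apex of one of the two caps.

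**Storage rule.** A line follows its slope from the root towards a leaf. It is stored at the first cap whose apex it is above, or at the leaf if there is none.

This rule ensures (R1). We also maintain three invariants.

- **(I1)** For each child $u$ of an internal node $v$, at least $k$ lines of $S_u$ are above the apex of the fork of $v$.
- **(I2)** For each cap of $v$, at most $9k$ lines of $S_v$ are above its apex.
- **(I3)** Each leaf $v$ has $\Lambda\le|S_v|\le K$. The lower bound is waived if the tree is a single leaf.

Thus every group has size at most $K$.

Consider the lines counted in (I1). Those of the right child exceed the guard for $t\ge s_v$, and those of the left child exceed it for $t\le s_v$. Therefore:

**(F3)** At every $t$, at least $k$ lines of $S_v$ are strictly higher than $\zeta_v(t)$.

This gives (R2). During rebalancing, up to two forks may temporarily have no apex. They are exempt from (I1) and have no far child.

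### 4.2 Choosing an apex

**Lemma 8.** *Given a base node $v$ and an abscissa $t$, we can find in polylog time a set $V(v,t)$ of $O(H^2)$ base nodes with the following property. If $\ell\in S_v$, and fewer than $10k$ lines of $S_v$ are strictly higher than $\ell$ at $t$, then $\ell$ is stored in $V(v,t)$. The set depends only on the base tree and the apexes of the forks.*

*Proof.* For $u$ in the subtree of $v$, let $b(u)$ be the minimum of $\zeta_w(t)$ over the nodes $w$ at which the path from $v$ to $u$ takes the far child. The empty minimum is $+\infty$. By (F2), the lines stored at $u$ have value at most $b(u)$ at $t$.

Starting at $v$, visit nodes in nonincreasing order of $b$, parents before children. Stop after $11H^2$ nodes, or earlier if the subtree is exhausted. Let $V(v,t)$ consist of the visited nodes and the ancestors of $v$.

Suppose some node is unvisited, and let $y$ be the last value of $b$ visited. The visited nodes decompose into downward paths of at most $H$ nodes each. All but three of these paths start at a far child, so at least $10H$ far children were visited.

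Ten of their parents have the same depth, and hence disjoint sets $S_w$. Each of these parents has $\zeta_w(t)\ge y$. By (F3), at least $10k$ lines of $S_v$ have value greater than $y$. Every line stored at an unvisited node of the subtree has value at most $y$. ∎

Next we need a small summary of each group. We use Willard's recursive partition [19] and the following theorem of Megiddo [13]: in linear time, a planar point set can be divided into four parts, of equal size up to rounding, that lie in the four closed quadrants of two lines.

View lines as points again. A halfplane *splits* a set if it contains some but not all of its points.

**Lemma 9.** *In $O(\log L)$ worst-case time per update, a group can be kept partitioned into polylog many classes so that the classes split by any halfplane contain at most $e=k/L^3$ points in total. The space is linear in the size of the group, plus $O(k)$.*

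*Proof.* Keep the points in a queue. At each update, also remove and reinsert the oldest point.

Divide time into epochs of $b=e/8$ updates. The points inserted or reinserted during one epoch form a *block*, of size at most $2b$. A point leaves its block within $K$ updates, so only $O(K/b)=O(L^4)$ blocks are nonempty. Each of the two newest blocks is a single class. Together they hold at most $e/2$ points.

During the epoch after a block is completed, partition a snapshot of it by $j$ recursive rounds of Megiddo's algorithm, and link the surviving points to their classes. Choose $j=O(\log L)$ minimal with $(3/4)^j\le L^{-5}$. Then $4^j$ is polylog and at most $b$. The work is $O(bj)$, and we spread it evenly over the epoch.

A halfplane can be perturbed to have a generic boundary without changing which points it contains. That boundary meets at most three of any four quadrants. So the halfplane splits at most $3^j$ classes per block, each of size $O(b/4^j)$. Over all the older blocks, these classes hold $O(K(3/4)^j)=O(k/L^4)\le e/2$ points. ∎

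The *sketch* of a group has one current member of each class, with multiplicity equal to the size of the class.

Every group carries a hull structure and a sketch. The group of a cap $w$ also has a balanced tree ordered by value at $s_w$. Inserting or deleting a line in a group thus costs $O(T(K))$.

**Lemma 10.** *Given an internal base node, we can find in polylog time a point that has between $2k$ and $4k$ lines of $S_u$ above it, for each of the two children $u$.*

*Proof.* Take the union of all sketches and restrict it to the slope interval of $u$. Let $\lambda_u(t)$ be the $3k$-th highest value of this multiset at $t$. Let $y_j$ be the $j$-th highest value of $S_u$ at $t$.

For $j\le10k$, consider the lines of $S_u$ with value at least $y_j$. By general position there are $j$ or $j+1$ of them, and all are stored in $V(u,t)$. As points, they are cut out by three halfplanes. A sketch therefore miscounts them by at most $3e$, and it counts them exactly if its group contains none of them. The total error is $O(H^2e)\le k/2$.

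Taking $j=2k$ and $j=4k$ gives
$$y_{4k}\le\lambda_u(t)<y_{2k}.$$
So between $2k$ and $4k$ lines of $S_u$ are above $(t,\lambda_u(t))$. It also follows that $\lambda_u(t)$ can be evaluated in polylog time from the sketches in $V(u,t)$ alone.

Each $\lambda_u$ is continuous and piecewise linear. Every slope of $\lambda_{\rm left}$ is less than every slope of $\lambda_{\rm right}$. Hence the two graphs cross exactly once, at an abscissa $s$, and their crossing is the point we want.

We find it by parametric search [12]. The evaluation procedure depends on $t$ only through the signs of linear functions of $t$. Simulate it at the unknown $s$. To decide a sign, evaluate $\lambda_{\rm left}-\lambda_{\rm right}$ at the root of that linear function; this tells us on which side of the root $s$ lies. The simulation returns the two lines that meet at the crossing. Its running time is the square of a polylog. ∎

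### 4.3 Moving an apex

We move the apex of a cap $a$ at a base node $v$ vertically, in small steps. Both kinds of step preserve the storage rule.

**Lower.** We are given a target $(s_a,y^*)$, with $y^*\le y_a$, that has at most $9k$ lines of $S_v$ above it.

Among the lines under $a$ that are above the target, move the $q$ highest at $s_a$ into $G_a$. Take one more if there is a tie, and take all of them if there are fewer than $q$. Set $y_a$ to the highest value among those that remain, or to $y^*$ if none remain.

All these lines are stored in $V(v,s_a)$. We extract them in order using a heap of the top lines of the relevant groups.

**Raise.** This step is applied only to a cap whose apex the fork is not using.

Remove the $q$ lowest lines of $G_a$ at $s_a$, with the same conventions. Set $y_a$ to the highest of their values, or to $+\infty$ if the group is now empty. Insert the removed lines where the storage rule requires.

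By (I2) and Lemma 8, their destinations lie in $V(v,s_a)$. Viewed as a point, a removed line has its destination determined by its position relative to $O(H^2)$ straight lines, which represent the apexes and splitters in $V(v,s_a)$. In polylog time, build a slab point-location structure [7] for their arrangement and label its faces with destinations. Each destination is then found in $O(\log L)$ time.

Either step costs $O(q\,T(K))$ and modifies $O(H^2)$ groups.

**The cycle.** Every internal base node repeats the following cycle of steps. At the start, the fork uses the apex of the first cap, and the second cap is at height $+\infty$.

1. Choose a target $(s,y^*)$ by Lemma 10, and put the second cap at $(s,+\infty)$.
2. Lower the second cap until it reaches the target.
3. Give the fork the apex of the second cap.
4. Raise the first cap to $+\infty$, and then exchange the two caps.

We have a routing tree after every step, so the cycles of different nodes can be interleaved freely.

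### 4.4 Scheduling and rebalancing

We use a standard cup-game bound, in the style of [6, 11].

**Lemma 11.** *Consider $N$ nonnegative counters, initially zero. In each round an adversary adds a total of at most $d$. Then a largest counter is decreased by $2d$, or set to zero if it is smaller than $2d$. Counters may also be reset between rounds. Then no counter ever exceeds $d(2\ln N+3)$.*

*Proof.* Let $\Phi=\sum_i \exp(c_i/2d)$, and let $M$ be its largest term after the additions of a round. The additions raise $\Phi$ by at most $M/2$. If the largest counter is at least $2d$, the decrease lowers $\Phi$ by more than $M/2$. Otherwise every term is at most $\exp(1)$. By induction, $\Phi\le N\exp(1)$ after every round. So each counter is then at most $2d(\ln N+1)$, and it is at most $d$ larger during a round. ∎

An *ordinary update* inserts or deletes the line at the group given by the storage rule and applies Proposition 7(b). It takes $O(L\log L+T(K))$ time.

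After at most $Q$ ordinary updates we take a *break*, which has three parts.

**Part 1: advance the cycles.** Each internal base node has a counter, and the counters are kept in a priority queue. Put $d=q/320$. Process the updates since the last break in batches of $d/H$. Each update adds $1$ to the counter of every internal node whose interval contains its slope.

After each batch, decrease a largest counter as in Lemma 11, and perform one step of that node's cycle. In total this is $O(QH/d)=O(L^3)$ steps.

**Part 2: rebalance.** Leaves have their own counters, which count the updates in their intervals. Add the recent updates and choose a leaf with the largest counter. Merge it with an adjacent leaf. Divide the result into $O(1)$ leaves with $2\Lambda\le|S_v|\le4\Lambda$, and set their counters to zero. If the tree is a single leaf, reset its counter, and divide it only if it has more than $4\Lambda$ lines.

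These changes can be made with $O(L)$ rotations and $O(1)$ splits of a leaf or merges of two sibling leaves:

- To insert a splitter, split a leaf and perform the AVL rotations.
- To delete a splitter, rotate it down until both its children are leaves, and merge them. The resulting tree differs from the outcome of standard AVL deletion only in a subtree of $O(L)$ nodes containing the root. Any two shapes of that subtree are connected by $O(L)$ rotations, since both can be rotated into a path.

The height stays $O(L)$ throughout.

Before an internal node is rotated or removed, we *clear* it: discard its target and its fork's apex, and raise both caps to $+\infty$. Rotating two cleared nodes does not affect where any line is stored.

After a rotation or a leaf split, we *initialize* each internal node involved: choose a target, lower the first cap to it, give the fork that apex, and set the counter to zero. At every other internal node, the children's intervals are unchanged.

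Clearing or initializing a node takes $O(k/q)$ steps. Splitting or merging leaves moves $O(\Lambda)$ lines.

**Part 3: repair.** Parts 1 and 2 do not use the data of Section 3, and they modify only polylog many nodes. Discard the old data of these nodes. Apply Proposition 7(a), bottom-up, to the modified nodes and their ancestors, and recompute $\Psi(\ell_1)$. This takes polylog time.

**Lemma 12.** *The invariants always hold, and a break takes $O(QL\,T(K))$ time.*

*Proof.* Apply Lemma 11 to the leaf counters, with $Q$ in place of $d$. A leaf receives at most $\Lambda$ updates between resets of its counter. Its size therefore stays in $[\Lambda,5\Lambda]$, apart from the single-leaf exception. A merged leaf has at most $10\Lambda=K$ lines. This proves (I3).

A target chosen at $v$ *lives* until its cap has been raised back to $+\infty$ or $v$ is cleared. We claim that $S_v$ receives at most $k$ updates during this life.

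The claim implies (I1), (I2) and the precondition of Lower. Indeed, a target starts with between $2k$ and $4k$ lines of each child above it, and the apex of its cap is never lower than the target.

Suppose the claim first fails at some update. Until then, at most $9k$ lines of $S_v$ have been above any one target at any time in its life, counting a reinserted line as new. Lowering and raising are monotone, so each moves such a line at most once. Every step of either, except the last, moves at least $q$ lines. A cycle therefore has at most $18k/q+O(1)\le20k/q$ steps.

A target lives for at most two cycles, and each step accompanies a decrease of at most $2d$ in the counter of $v$. Every update to $S_v$ during the life has been removed from the counter, is still on the counter, or is among the at most $Q$ updates since the last break. The number of these updates is thus at most
$$2d\cdot\frac{40k}{q}+d(2\ln N+3)+Q\le\frac k4+\frac k4+\frac k2=k,$$
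a contradiction.

For the running time, Part 1 costs $O(L^3q\,T(K))$, Part 2 costs $O((Lk+\Lambda)T(K))$, and Part 3 takes polylog time. Each is $O(QL\,T(K))$. ∎

## 5. Proof of Theorem 2

To spread out the breaks, keep two independent copies of the structure and exchange their roles every $Q/2$ updates.

The *live* copy performs ordinary updates and answers all queries. The other copy queues the incoming updates. During the first $Q/4$ of them it executes one break, doing $O(L\,T(K))$ work per update. During the next $Q/4$ it performs two queued updates per incoming update. It is then up to date and becomes live.

Each copy performs at most $Q$ ordinary updates between breaks, so Lemma 12 applies to both. The worst-case time per update is
$$O(L\log L+L\,T(K))=O(L\,T(K)).$$
By Proposition 7, the live copy provides the List interface, and the Tree interface with height $O(L)$.

There are $O(1+n/\Lambda)$ base nodes. Each uses $O(k)$ words, plus space linear in the sizes of its groups. The total space is $O(n+k)$.

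Finally, standard global rebuilding [15] keeps $N=\Theta(n)$. When $n$ has changed by a constant factor, we fill a structure with a new value of $N$ in the background, using $O(1)$ additional operations per update. For $n$ below a constant we use [16].

The space is now $O(n)$, and $K\le\log^c n$ for an absolute constant $c$. This proves Theorem 2. ∎
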